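# Random points on any hypersurface have near-linear Delaunay complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ independent random points with bounded density on any fixed piecewise smooth, or merely Lipschitz, hypersurface of $\mathbb R^D$ have a Delaunay complex of expected size $O(n\log n)$. The bound is sharp for every $D\ge3$ and survives arbitrary bounded additive noise. A high-probability version proves Erickson's 2001 conjecture for surfaces in $\mathbb R^3$, where the best general bound was $n^{3/2}\,\mathrm{polylog}\,n$. For generic smooth hypersurfaces the expected size is $O(n)$ in every dimension. Genericity cannot replace randomness: in high dimension there is an open set of hypersurfaces with well-spaced samples of complexity $n^{\Omega(D^{1/3})}$.

## 1. Introduction

Throughout, $D\ge2$ is fixed, $m=D-1$, and $\sigma$ is $m$-dimensional Hausdorff measure on $\mathbb R^D$. The Delaunay complex $\operatorname{Del}X$ of a finite set $X$ consists of the polytopes $\operatorname{conv}(X\cap S)$, where $S$ is a sphere with no point of $X$ strictly inside. Its number of faces is $|\operatorname{Del}X|$.

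Arnal, Cohen-Steiner and Divol [2] proved that the distance function to a generic submanifold $M$ has finitely many critical points. They also proved that the distance function $d_X$ to a *well-spaced* sample of $M$ (one that is $\varepsilon$-separated and $O(\varepsilon)$-dense) has boundedly many critical points away from $M$.

We ask how complicated the whole function $d_X$ is. Its combinatorial description is the Voronoi diagram, which is dual to $\operatorname{Del}X$. Each critical point of $d_X$ corresponds to its own Delaunay face. A filtration of $\operatorname{Del}X$ computes the Čech persistence diagram, and many surface reconstruction algorithms begin by building this complex. For $n$ points its size can be $\Theta(n^{\lceil D/2\rceil})$, yet on surface samples it appears to be linear.

### Previous results

For a fixed surface in $\mathbb R^3$, the following bounds were known.

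- **Polyhedral surfaces.** Random samples have near-linear complexity (Golin and Na [14]). Well-spaced samples have linear complexity (Attali and Boissonnat [4]).
- **Generic smooth surfaces.** Well-spaced samples have complexity $O(n\log n)$ (Attali, Boissonnat and Lieutier [5]). For Poisson samples, Devillers and Duménil [7] proved $O(n\log^2n)$ in expectation, and Duménil [10] obtained a linear bound.
- **The cylinder.** Well-spaced samples can have complexity $\Omega(n^{3/2})$ (Erickson [12]). Random samples have expected complexity $\Theta(n\log n)$ (Devillers, Erickson and Goaoc [8]).
- **Arbitrary surfaces.** Random samples have complexity $n^{3/2}\,\mathrm{polylog}\,n$ with high probability (Erickson [13]).

Erickson [13] conjectured that "for *any* fixed piecewise-smooth surface, the Delaunay triangulation of a sufficiently dense uniform random sample has near-linear complexity with high probability."

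In higher dimension, Amenta, Attali and Devillers [1] found the tight bound for well-spaced samples of polyhedra. It is linear in codimension one. We know of no earlier near-linear bound for general, or even generic, curved hypersurfaces when $D\ge4$.

### New results

For a unit vector $e$, let $\pi_e$ be the orthogonal projection onto $e^\perp$. Let $0<\eta\le1$. A closed set $\Gamma$ is an *$\eta$-graph* (in direction $e$) if
$$|\pi_e(x-x')|\ge\eta|x-x'|\qquad\text{for all }x,x'\in\Gamma .$$
Compact piecewise $C^1$ hypersurfaces and boundaries of convex bodies are finite unions of such graphs. The pieces may have boundary, cross each other or be tangent.

A measure $\nu$ on the closed unit ball is *$(\eta,W)$-dominated* if
$$\nu\le\sum_j(\sigma|_{\Gamma_j})*w_j$$
for finitely many $\eta$-graphs $\Gamma_j$ and positive measures $w_j$ with $\sum_jw_j(\mathbb R^D)\le W$. The *intensity* of independent random points $X=\{X_1,\dots,X_n\}$ is the sum of their laws. We assume $n\ge2$.

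**Theorem A.** *If the intensity is $(\eta,W)$-dominated, then*
$$\mathbb E|\operatorname{Del}X|\le C(D,\eta)\,W\log(2+W).$$
*For each $s>0$, with probability at least $1-n^{-s}$,*
$$|\operatorname{Del}X|\le C(D,\eta,s)\,W\log^D(2+W).$$
*For $D\ge3$, uniform samples of $S^1\times[0,1]^{D-2}$ satisfy $\mathbb E|\operatorname{Del}X|\ge c\,n\log n$.*

For samples with bounded density on a fixed piecewise smooth hypersurface, one can take $W=O(n)$ after rescaling. **This proves Erickson's conjecture, in every dimension.** No lower bound on the density is needed. One still has $W=O(n)$ after adding independent, uniformly bounded noise of any law and any amplitude.

**Theorem B.** *Among the smooth embeddings of a closed $m$-manifold in $\mathbb R^D$, there is a $C^4$-open and $C^\infty$-dense set whose images $M$ have the following property. If the intensity satisfies $c_0n\,\sigma|_M\le\nu\le C_0n\,\sigma|_M$, then*
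$$\mathbb E|\operatorname{Del}X|\le C(M,c_0,C_0)\,n .$$

**Theorem C.** *For $D\ge56$ there is a nonempty $C^4$-open set of smooth embeddings $S^m\to\mathbb R^D$ whose images have, for every small $\varepsilon$, an $\varepsilon$-separated, $O(\varepsilon)$-dense subset $X$ with*
$$|\operatorname{Del}X|\ge c|X|^{12/11}.$$
*For large $D$, the exponent can be replaced by $c'D^{1/3}$, with $c'>0$ absolute.*

Thus the theorem of [5] fails in high dimension under any genericity assumption, including that of [2]. On the other hand, if each point of a well-spaced sample is moved to an independent uniform point of $M$ within distance $\varepsilon$, Theorem A applies.

### Method

We cover all balls of small mass by few sets of comparable mass, which we call *containers*. This strategy comes from the economic cap coverings of Bárány and Larman [6] and the collectors of [9]. See [3] for related coverings and [15] for log-concave measures.

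The measures here are singular, and the mass of a cap need not have any doubling property. The main new tool is a covering lemma for arbitrary measures (Lemma 3), which counts caps by the volumes of their projections. We then show that, on a hypersurface, every cap has a large projection at its own scale.

The letters $c,C$ denote positive constants that may change from line to line.

## 2. Containers for half-spaces

In this section $\mu$ is any finite, compactly supported Borel measure on $\mathbb R^{D+1}$, and constants depend only on $D$.

Let $K_s$ be the intersection of all closed half-spaces whose complement has mass at most $s$. It is a compact convex subset of $\operatorname{conv}(\operatorname{supp}\mu)$, and it decreases as $s$ grows.

**Lemma 1.** *A convex Borel set disjoint from $K_s$ has mass at most $(D+2)s$.*

*Proof.* By inner regularity, and by taking convex hulls, we may assume the set is compact. By Helly's theorem it is covered by the complements of at most $D+2$ of the half-spaces defining $K_s$. ∎

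Fix $t>0$ and $\Lambda\ge D+3$, and put $K=K_t$. Call a nonconstant affine function $b$ *normalized* if
$$\mu\{b\le0\}\le t,\qquad \mu\{b<1\}\le\Lambda t\le\mu\{b\le1\}.$$
Then $b\ge0$ on $K$ and $b\ge1$ on $K_{\Lambda t}$. By Lemma 1 there is a point $z_b\in K$ with $b(z_b)\le1$. Define the *cap*
$$P_b=K\cap\{b\le2\}.$$
By convexity,
$$z_b+\frac{z-z_b}{L}\in P_b\qquad\text{whenever }z\in K\text{ and }L\ge\max(1,b(z)).\tag{1}$$

**Lemma 2.** *If $b$ is normalized and $g$ is affine with $|g|\le1/4$ on $P_b$, then $\mu\{b+g\le0\}\le(D+2)\Lambda t$.*

*Proof.* Let $z\in K_{\Lambda t}$ and $L=b(z)\ge1$. By (1), $z=Lz'-(L-1)z_b$ with $z',z_b\in P_b$. Hence $|g(z)|\le(2L-1)/4<b(z)$. So $\{b+g\le0\}$ misses $K_{\Lambda t}$, and Lemma 1 applies. ∎

**Lemma 3 (shadow lemma).** *Let $\pi:\mathbb R^{D+1}\to\mathbb R^D$ be an affine surjection. Let $\mathcal F$ be a finite family of normalized functions whose shadows $S_b=\pi(P_b)$ lie in a Borel set $\Omega$ and have volume at least $v>0$. Then there are at most $C\operatorname{vol}(\Omega)/v$ closed sets, each of mass at most $C\Lambda t$, such that every half-space $\{b\le0\}$ with $b\in\mathcal F$ lies in one of them.*

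*Proof.* **Reductions.** Choose a vector spanning the kernel of the linear part of $\pi$, and let $\beta_b$ be the derivative of $b$ along it. Splitting $\mathcal F$ in two and reversing this vector for one part, we may assume that all $\beta_b\ge0$.

Let $\Delta_b$ be a simplex of maximal volume in $S_b$. Up to sign, a barycentric coordinate of a point is the factor by which the volume of the simplex changes when that point replaces a vertex. The barycentric coordinates of $\Delta_b$ therefore lie in $[-1,1]$ on $S_b$. This gives $\operatorname{vol}\Delta_b\ge c\operatorname{vol}S_b\ge cv$.

Split $\mathcal F$ into classes with $V\le\operatorname{vol}\Delta_b<2V$, where $V=2^icv$ and $i\ge0$. It suffices to find $C\operatorname{vol}(\Omega)/V$ containers for each class.

**Leaders.** Let $\Delta'_b$ be $\Delta_b$ shrunk by the factor $1/2$ about its centroid. Scan the class in order of nonincreasing $\beta_b$. Declare $b$ a *leader* if $\Delta'_b$ is disjoint from the shrunken simplices of all earlier leaders. There are at most $2^D\operatorname{vol}(\Omega)/V$ leaders. Each $b$ can be assigned to a leader $a$, possibly itself, such that
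$$\beta_b\le\beta_a,\qquad\Delta'_a\cap\Delta'_b\ne\emptyset .$$
We show that $O(1)$ containers suffice for all functions assigned to one leader $a$.

**Comparison with the leader.** Put $s_b=\beta_b/\beta_a\in[0,1]$, with $s_b=0$ if $\beta_a=0$. Then
$$b=s_ba+\alpha_b\circ\pi$$
for an affine function $\alpha_b$ on $\mathbb R^D$. Since $a,b\ge0$ on $K$, we have $\alpha_b\ge-2$ on $S_a$ and $\alpha_b\le2$ on $S_b$.

Take a point of $\Delta'_a\cap\Delta'_b$. Its barycentric coordinates in $\Delta_a$ are at least $1/(2D+2)$, and $\alpha_b+2\le4$ there. Consequently
$$0\le\alpha_b+2\le L:=8(D+1)\qquad\text{at the vertices of }\Delta_a.\tag{2}$$

Each vertex of $\Delta_a$ is $\pi(z)$ for some $z\in P_a$, and (2) gives $b(z)\le L$. By (1), $\Delta_a$ lies in the dilate of $S_b$ by the factor $L$ about $\pi(z_b)$. This dilate also contains $S_b$. Every simplex in it has volume at most $L^D\operatorname{vol}\Delta_b\le2L^D\operatorname{vol}\Delta_a$. Hence the barycentric coordinates of $\Delta_a$ are bounded by $2L^D$ in absolute value on $S_b$.

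Set $\theta=L^{-D-1}$. Let $g_1,\dots,g_{2^{D+1}}$ be the affine functions with values $\pm\theta$ at the vertices of $\Delta_a$. We have shown that
$$|g_j|\le2(D+1)L^D\theta=\tfrac14\quad\text{on }S_b,\qquad\text{for every }b\text{ assigned to }a.\tag{3}$$

**The containers.** By (2), the functions assigned to $a$ split into $O(1)$ groups, within each of which the value of $\alpha_b$ at every vertex of $\Delta_a$ varies by at most $\theta$. In each group, choose $b_*$ with the least $s_{b_*}$. For $b$ in that group,
$$b=b_*+(s_b-s_{b_*})\,a+(\alpha_b-\alpha_{b_*})\circ\pi .$$
Here $s_b-s_{b_*}\ge0$, and $\alpha_b-\alpha_{b_*}$ is a convex combination of the $g_j$. Therefore
$$\{b\le0\}\subset\{a\le0\}\cup\bigcup_j\{b_*+g_j\circ\pi\le0\}.$$
The right side depends only on the group. By (3) and Lemma 2, its mass is at most $C\Lambda t$. ∎

The next lemma supplies lower bounds on volume. Put $\Lambda_0=(D+2)^2$.

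**Lemma 4.** *Let $b$ be normalized and let $G:\mathbb R^{D+1}\to\mathbb R^k$ be affine, with $1\le k\le D$. Suppose that a measure $\mu'\le\mu$ satisfies $\mu'\{b\le1\}\ge\Lambda_0t$, and that $G_*\mu'$ has Lebesgue density at most $H$. Then $\operatorname{vol}_kG(P_b)\ge ct/H$.*

*Proof.* Let $T$ be a $k$-simplex containing $G(P_b)$. Its complement is a union of $k+1$ open half-spaces. The preimage of each, intersected with $\{b\le1\}$, is convex and misses $K$. By Lemma 1,
$$H\operatorname{vol}T\ge\mu'(G^{-1}T)\ge\Lambda_0t-(D+1)(D+2)t\ge t .$$
The infimum of $\operatorname{vol}T$ is at most $C\operatorname{vol}G(P_b)$. Indeed, one can dilate a maximal inscribed simplex by the factor $k+2$, and the infimum is zero if $G(P_b)$ lies in a hyperplane. ∎

## 3. Containers for balls

**Proposition 5.** *Let $\nu$ be $(\eta,W)$-dominated and let $t>0$. For any finite family of closed balls of mass at most $t$, there are at most*
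$$C\Bigl(1+\frac Wt\log\Bigl(2+\frac Wt\Bigr)\Bigr)$$
*Borel sets of mass at most $Ct$ such that each ball lies in one of them. Here $C=C(D,\eta)$.*

*Proof.* **Preliminaries.** Fix a finite $\eta/4$-dense set $E$ of unit vectors. Each $\Gamma_j$ is an $\eta/2$-graph in some direction $e\in E$. By the Radon–Nikodym theorem, we can write $\nu=\sum_{e\in E}\nu_e$, where $\nu_e$ is dominated by the terms assigned to the direction $e$.

Projection along the graph directions gives
$$\nu(\overline B(y,\rho))\le CW\rho^m.\tag{4}$$
For a dyadic cube $Q$, put
$$W(Q)=\sum_jw_j\{\xi:(\Gamma_j+\xi)\cap\overline Q\ne\emptyset\}.$$
Consider the dyadic cubes of side $r\le1$ that meet the unit ball. An $\eta$-graph meets at most $Cr^{-m}$ of their closures, because $r$-separated points of the graph have $\eta r$-separated projections. Summing over these cubes,
$$\sum_QW(Q)\,r^m\le CW.\tag{5}$$

Set $\kappa=\eta/(8\sqrt D)$. Let $C_1$ bound the number of dyadic cubes of a common side $r>\kappa\rho/2$ that can meet a ball of radius $\rho$. Set
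$$\Lambda=D+2+C_1|E|\Lambda_0 .$$
If $\nu(\mathbb R^D)\le\Lambda t$, one container suffices. Assume otherwise.

**Lifting.** Let $\mu$ be the image of $\nu$ under $x\mapsto\hat x=(x,|x|^2)$. For $y\in\mathbb R^D$, consider the affine function
$$q_y(x,h)=h-2x\cdot y+|y|^2=|x-y|^2+(h-|x|^2).$$
On $K$ we have $|x|^2\le h\le1$. Thus, at each point of $K$, the quantity $\sqrt{q_y}$ is at least $|x-y|$ and is $1$-Lipschitz in $y$.

For a ball $B=\overline B(y,R)$ in the family, let
$$\gamma_0=\sup\{\gamma:\mu\{q_y-R^2<\gamma\}\le\Lambda t\}.$$
Then $0<\gamma_0<\infty$. The function $b=(q_y-R^2)/\gamma_0$ is normalized, and $B=\{x:b(\hat x)\le0\}$. We also regard $b$ as a function on $\mathbb R^D$ through the lift.

**The scale and type of a ball.** Put
$$\rho=\min_{y}\ \max_{P_b}\sqrt{q_y}\ \le1,$$
and let $y_*$ attain the minimum. The convex set $\{b\le1,\ q_{y_*}>\rho^2\}$ misses $K$. By Lemma 1,
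$$\nu\bigl(\{b\le1\}\cap\overline B(y_*,\rho)\bigr)\ge(\Lambda-D-2)t=C_1|E|\Lambda_0t .$$
In particular $\rho\ge c(t/W)^{1/m}$, by (4).

Let $r$ be the power of two with $\kappa\rho/2<r\le\kappa\rho$. By the pigeonhole principle, there are a dyadic cube $Q$ of side $r$ meeting $\overline B(y_*,\rho)$ and a direction $e\in E$ with
$$\nu_e(Q\cap\{b\le1\})\ge\Lambda_0t.\tag{6}$$
Choose one such pair $(Q,e)$ and call it the *type* of $B$. We claim that
$$\text{the balls of type }(Q,e)\text{ need at most }CW(Q)r^m/t\text{ containers}.\tag{7}$$
There are $O(\log(2+W/t))$ possible values of $r$, so (5) and (7) imply the proposition.

**Proof of (7).** Let $y$ now be the center of $Q$, and define
$$\pi(x,h)=\Bigl(\frac{\pi_e(x-y)}r,\ \frac{q_y(x,h)}{r^2}\Bigr)\in e^\perp\times\mathbb R .$$
This affine surjection depends only on the type. Let $b$ belong to a ball of this type. Since $|y-y_*|\le2\rho$,
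$$\rho\le\max_{P_b}\sqrt{q_y}\le3\rho .$$
Hence $S_b=\pi(P_b)$ lies in the fixed bounded set
$$\Omega=\{(u,s):|u|^2\le s\le36\kappa^{-2}\},$$
and it contains a point $(u_1,s_1)$ with $s_1\ge\kappa^{-2}$. By (6) and Lemma 1, the convex set $\{b\le1,\ q_y\le Dr^2/4\}$ meets $K$. So $S_b$ also contains a point $(u_0,s_0)$ with $s_0\le D/4$.

We project along the segment joining these two points. Put
$$\omega=\frac{u_1-u_0}{s_1-s_0},\qquad T(u,s)=u-s\omega,\qquad G=T\circ\pi .$$
Then $|\omega|\le1/(\sqrt{s_1}-\sqrt{s_0})\le2\kappa$. The function $|x-y|^2$ is $\sqrt D\,r$-Lipschitz on $Q$. Therefore, if $x,x'\in Q$ lie on one $\eta/2$-graph in direction $e$,
$$|G(\hat x)-G(\hat x')|\ge\Bigl(\frac\eta2-2\kappa\sqrt D\Bigr)\frac{|x-x'|}r=\frac{\eta\,|x-x'|}{4r}.$$
It follows that the image of $\nu_e|_Q$ under $x\mapsto G(\hat x)$ has density at most $(4r/\eta)^mW(Q)$. By (6) and Lemma 4,
$$\operatorname{vol}_mT(S_b)\ge\frac{ct}{W(Q)r^m}.$$

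The volume-preserving shear $(u,s)\mapsto(T(u,s),s)$ takes $S_b$ to a convex set that projects onto $T(S_b)$ and contains a vertical segment of length $s_1-s_0\ge1$. The length of its vertical chords is a concave function on $T(S_b)$. Comparison with a cone gives
$$\operatorname{vol}_DS_b\ge\frac1D\operatorname{vol}_mT(S_b)\ge\frac{ct}{W(Q)r^m}.$$
Apply Lemma 3 and pull the containers back by the lift. This proves (7). ∎

## 4. Proof of Theorem A

We pass from containers to faces by Vapnik–Chervonenkis symmetrization.

**Lemma 6.** *Suppose the intensity $\nu$ of $X$ vanishes on every sphere of dimension at most $D-2$. Suppose also that, for every $t\ge1$ and every finite family of closed balls $B$ of mass at most $t$, there are at most $N$ Borel sets of mass at most $C_2t$ such that each $B\cap\operatorname{supp}\nu$ lies in one of them.*

*Then $\mathbb E|\operatorname{Del}X|\le CN$, and $|\operatorname{Del}X|\le C_sN\log^Dn$ with probability at least $1-n^{-s}$. The constants depend only on $D$, $C_2$ and, in the second case, $s$.*

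*Proof.* The vertices of a $j$-dimensional face lie on the $(j-1)$-sphere through $j+1$ affinely independent ones among them. Hence, almost surely, the points are distinct and all faces of dimension less than $D$ are simplices. The number of $D$-faces is at most twice the number of $(D-1)$-faces. The vertex set of each face equals $X\cap B$ for a closed ball $B$ with rational center and radius.

For a family $\mathcal B$ of balls, let $\tau(\mathcal B)$ count the distinct sets $X\cap B$, $B\in\mathcal B$, having at most $D$ elements. By monotone convergence, it suffices to prove both bounds for $\tau(\mathcal B)$, uniformly over finite families $\mathcal B$.

**Expectation.** For $t=2,4,8,\dots$, group the balls with mass in $(t/2,t]$. For $t=1$, group those with mass at most $1$. Split each group into at most $N$ parts according to container, and let $\mathcal C$ be a part, with container $U$.

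Let $X'$ be an independent copy of $X$, and let $Y$ count the points of $X$ and $X'$ in $U$. It is a sum of independent Bernoulli variables with $\mathbb EY\le2C_2t$, so $\mathbb E(1+Y)^{D+1}\le Ct^{D+1}$. For $t<16$ this already gives $\mathbb E\tau(\mathcal C)\le C$.

Let $t\ge16$. By Chebyshev's inequality, each ball in $\mathcal C$ contains at least $t/4$ points of $X'$ with probability at least $1/2$. Thus $\mathbb E\tau(\mathcal C)\le2\mathbb E\tau'$, where $\tau'$ counts the traces of $\mathcal C$ on the $2n$ points that contain at most $D$ points of $X$ and at least $t/4$ points of $X'$.

Swap each pair $(X_i,X_i')$ independently with probability $1/2$. This preserves the joint law. For fixed positions of the $2n$ points there are at most $(1+Y)^{D+1}$ traces, since balls have VC-dimension $D+1$. A trace can contribute to $\tau'$ only if it meets at least $t/4$ pairs. Each such pair independently gives it a point of $X$ with probability at least $1/2$. If $\ell$ is the resulting number of points of $X$ in the trace, then
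$$\mathbb P(\ell\le D)\le2^D\,\mathbb E2^{-\ell}\le2^D(3/4)^{t/4}.$$
Therefore $\mathbb E\tau(\mathcal C)\le Ct^{D+1}(3/4)^{t/4}$. Summing over the parts and over $t$ gives $\mathbb E\tau(\mathcal B)\le CN$.

**High probability.** We may assume $N\le(n+1)^D$, since otherwise the bound is trivial. Take $t=C_s\log n$ with $C_s$ large.

Apply the preceding argument to all balls of mass greater than $t/2$, with $U=\mathbb R^D$. The probability that one of them contains at most $D$ points is at most $Cn^{D+1}(3/4)^{t/4}$. The other balls have $N$ containers of mass at most $C_2t$. By Chernoff's bound, all of these contain at most $(2C_2+1)t$ points, except with probability $Ne^{-t}$.

The two exceptional probabilities sum to at most $n^{-s}$. Outside these events, $\tau(\mathcal B)\le CNt^D$. ∎

For a dominated intensity we have $n\le CW$, and spheres of dimension at most $D-2$ are null. Proposition 5 allows $N=CW\log(2+W)$ in Lemma 6. This proves the upper bounds of Theorem A. If some $D$-faces are not simplices, coning each from a vertex gives a triangulation satisfying the same bounds.

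**Sharpness.** We extend the cylinder example of [8]. Use coordinates $(\theta,u)$ on $S^1\times[0,1]^{m-1}$. Consider two sample points $(\theta_0,u_0)\pm(a,h)$, with $0<|a|\le1$ and $h\ne0$. Put $\lambda=|h|^2/(1-\cos a)$.

The ball with center $(\frac\lambda2\cos\theta_0,\frac\lambda2\sin\theta_0,u_0)$ and with both points on its boundary meets the cylinder in the set
$$\lambda\bigl(1-\cos(\theta-\theta_0)\bigr)+|u-u_0|^2\le2|h|^2 .$$
This set has area at most $C|a||h|^{m-1}$. So, for large $n$, a pair with $|a||h|^{m-1}\le1/n$ spans a Delaunay edge with probability at least $c$.

For a random pair, $|a|$ and $|h|^{m-1}$ are independent, with densities bounded below near $0$. The condition therefore holds with probability at least $c(\log n)/n$. Summing over pairs gives at least $cn\log n$ expected edges. ∎

## 5. Generic hypersurfaces: proof of Theorem B

### The genericity condition

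Let $M$ be a closed smooth hypersurface, scaled to lie in the unit ball. Let $\mathbf n$ be a unit normal and $\mathrm{II}$ the shape operator. For a unit vector $v\in T_xM$, set
$$\Psi(x,v)=\mathrm{II}\,v-\langle\mathrm{II}\,v,v\rangle v+\langle(\nabla_v\mathrm{II})v,v\rangle v\ \in T_xM .$$
This is a section of a rank-$m$ vector bundle over the $(2m-1)$-dimensional bundle of tangent directions. We impose the following condition.

**(R)** $\Psi$ is transverse to the zero section.

Since $\Psi$ depends on the $3$-jet of the embedding, (R) is $C^4$-open.

To prove density, perturb an embedding $i$ to $i+P\circ i$, where $P:\mathbb R^D\to\mathbb R^D$ is a small polynomial map of degree at most $3$. Varying $P$ realizes every variation of the $3$-jet at any given point. At a zero of $\Psi$, varying the quadratic terms changes the $v^\perp$-component of $\Psi$ arbitrarily. Varying the cubic terms changes only its $v$-component, again arbitrarily. By parametric transversality, (R) holds for almost every small $P$.

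Assume (R). Constants may now depend on $M,c_0,C_0$. With a constant $C_*$ fixed in Lemma 7 below, put
$$Z(\lambda)=\{x\in M:\ |\Psi(x,v)|\le C_*\sqrt\lambda\text{ for some unit }v\in T_xM\}.$$
We have
$$Z(\lambda)\text{ is covered by }C\sqrt\lambda\,R^{-m}\text{ balls of radius }R,\qquad0<R\le\sqrt\lambda\le1.\tag{8}$$
Indeed, if $\Psi$ has zeros, they form a compact $(m-1)$-manifold, and the distance to it is at most $C|\Psi|$. So $Z(\lambda)$ is covered by $C\lambda^{-(m-1)/2}$ balls of radius $C\sqrt\lambda$. The part of $M$ in each is covered by $C(\sqrt\lambda/R)^m$ balls of radius $R$. If $\Psi$ has no zeros, then $Z(\lambda)$ is empty for small $\lambda$, and (8) is immediate.

### Balls of small mass

Let $t\ge1$ and $\varepsilon=(t/n)^{1/m}$. We will find $O(1+\varepsilon^{-m})=O(n)$ containers of mass $O(t)$ as required by Lemma 6. This will prove Theorem B. If $\varepsilon$ is bounded below, one container suffices, so assume it is small.

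The measure $\nu$ is $(\eta,Cn)$-dominated. To a ball $B$ of mass at most $t$, attach $b,\rho,y_*,Q,r$ as in Proposition 5. Then $c\varepsilon\le r\le1$, and $\rho$ is comparable to $r$. Choose $\gamma>0$ so that
$$F(x):=\gamma\,(b(\hat x)-1)=A|x|^2+u\cdot x+u_0,\qquad A>0,\quad A+|u|=1 .$$
Then $B=\{F\le-\gamma\}$ and $\nu\{F<0\}\le\Lambda t$. The derivatives of $F|_M$ of orders $1$ to $4$ are uniformly bounded.

If $\min_MF=-h<0$, then $F<0$ on a geodesic ball of radius $c\min(\sqrt h,1)$. The lower bound on $\nu$ therefore gives the first estimate below. The second follows from the first by moving a distance $\varepsilon$ against the gradient:
$$F\ge-C\varepsilon^2\ \text{ on }M,\qquad|\nabla_MF|\le C\varepsilon\ \text{ on }M\cap\{F\le0\}.\tag{9}$$

Write $V(x,\lambda)$ for the geodesic ball of radius $c_1\lambda$ about $x$, where $c_1$ is a small constant.

**Lemma 7.** *The constants $C_*,c_1$ can be chosen so that $Z(1)=M$ and the following holds. Let $\sqrt\varepsilon\le\lambda\le1$, let $x\in M\setminus Z(\lambda)$, and suppose $F(x)\le0$. Then $\operatorname{Hess}_MF\ge\lambda$ on $V(x,\lambda)$, and $V(x,\lambda)\cap\{F\le0\}$ lies within geodesic distance $C\varepsilon/\lambda$ of $x$.*

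*Proof.* Taking $C_*$ large makes $Z(\lambda)=M$ unless $\lambda$ is small. So assume that $\lambda$ is small.

Suppose the least eigenvalue $\ell$ of $\operatorname{Hess}_MF(x)$ is at most $2\lambda$, and let $v$ be a unit eigenvector for it. Let $f$ be the restriction of $F$ to the geodesic through $x$ in direction $v$. Expand $f(\pm\sqrt\lambda)$ by Taylor's formula. Using (9), $f(0)\le0$ and $\varepsilon\le\lambda^2$, we get
$$\tfrac12\ell\lambda-\tfrac16|f'''(0)|\lambda^{3/2}\ge-C\lambda^2 .$$
Hence $|\ell|\le C\lambda$ and $|f'''(0)|\le C\sqrt\lambda$.

Put $k=\partial_{\mathbf n}F(x)$. Differentiating, and using (9) for the tangential part of the gradient,
$$\operatorname{Hess}_MF(x)=2A\,\mathrm{Id}+k\,\mathrm{II},\qquad f'''(0)=k\langle(\nabla_v\mathrm{II})v,v\rangle+O(\varepsilon).$$
The first identity gives $A\le C(|k|+\lambda)$. Also $|u|=|\nabla F(x)-2Ax|\le|k|+C\varepsilon+2A$. Since $A+|u|=1$ and $\lambda$ is small, we obtain $|k|\ge c$.

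Therefore $v$ is an eigenvector of $\mathrm{II}$, and $|\Psi(x,v)|\le C\sqrt\lambda$ with $C$ independent of $C_*$. For $C_*\ge C$ this contradicts $x\notin Z(\lambda)$.

Thus $\ell>2\lambda$. The least eigenvalue of the Hessian is uniformly Lipschitz, which proves the first assertion. At geodesic distance $d\le c_1\lambda$ from $x$ we then have $F\ge-C\varepsilon^2-C\varepsilon d+\lambda d^2/2$. This proves the second. ∎

### Counting containers

Put
$$\delta=\delta(r)=(r+\varepsilon/r)^{1/(m+1)} .$$
Then $\delta\ge\sqrt\varepsilon$ and $r\le\delta^{m+1}$. Summing over the dyadic $r\in[c\varepsilon,1]$, we also have $\sum_r\sqrt{\delta(r)}\le C$. Let $\delta_0$ be a small constant.

**Case 1: $\delta>\delta_0$, or $Q$ meets $Z(\delta)$.** By (8), and since $Q$ meets $M$, there are at most $C\sqrt\delta\,r^{-m}$ such cubes of side $r$. By (7), each needs at most $C\varepsilon^{-m}r^m$ containers. Summing over $r$ gives $C\varepsilon^{-m}$.

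**Case 2: $\delta\le\delta_0$, and $Q$ misses $Z(\delta)$.** By (6), we can choose $x\in Q\cap M$ with $F(x)\le0$. Since $r\le\delta^2$, we have $Q\cap M\subset V(x,\delta)$.

We first bound $\gamma$ from below. By (6), the set $Q\cap M\cap\{-\gamma<F\le0\}$ has mass at least $(\Lambda_0-1)t$, hence area at least $c\varepsilon^m$. By Lemma 7 it lies within distance $C\varepsilon/\delta$ of $x$. It meets each radial geodesic of $V(x,\delta)$ in a set of length at most $C\sqrt{\gamma/\delta}$, because $F$ has second derivative at least $\delta$ along that geodesic. Polar coordinates give $\varepsilon^m\le C(\varepsilon/\delta)^{m-1}\sqrt{\gamma/\delta}$. That is,
$$\gamma\ge c\,\delta^{2m-1}\varepsilon^2.\tag{10}$$

Next we show that
$$M\cap\{F\le0\}\subset V(x,\delta).\tag{11}$$
Suppose $x'\in M\setminus V(x,\delta)$ has $F(x')\le0$. A geodesic ball of radius $C\varepsilon$ about $x'$ has mass greater than $(D+2)t$. On this ball $F\le C\varepsilon^2$, by (9). The ball is also at distance at least $c\delta$ from $y_*$, since $|x-y_*|+\varepsilon\le Cr\le C\delta^2$.

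By Lemma 1 and (10), there is therefore a point $z\in K$ with
$$q_{y_*}(z)\ge c\delta^2,\qquad b(z)\le1+C\varepsilon^2/\gamma\le C\delta^{-(2m-1)} .$$
Since $q_{y_*}\ge0$ on $K$, (1) gives a point of $P_b$ at which $q_{y_*}\ge c\delta^{2m+1}$. But on $P_b$ we have $q_{y_*}\le\rho^2\le C\delta^{2m+2}$. This is a contradiction if $\delta_0$ is small enough, and (11) follows.

Let $\lambda$ be the least power of two such that $\lambda\ge\delta$ and $x\in Z(\lambda)$. Then $\sqrt\varepsilon\le\lambda\le1$, and $x\notin Z(\lambda')$ for $\lambda'=\max(\delta,\lambda/2)$. By (11) and Lemma 7 applied with $\lambda'$, the set $B\cap M$ lies within $C\varepsilon/\lambda$ of $x\in Z(\lambda)$.

By (8) with $R=\varepsilon/\lambda$, the set $B\cap M$ thus lies in one of $C\sqrt\lambda\,(\lambda/\varepsilon)^m$ balls $B'$ of radius $C\varepsilon/\lambda$, which do not depend on $B$. After rescaling $B'$ to the unit ball, $\nu|_{B'}$ is $(\eta,Ct\lambda^{-m})$-dominated. Proposition 5 provides $C\lambda^{-m}\log(2/\lambda)$ containers for this measure, and we intersect them with $B'$.

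The total number of containers in Case 2 is at most
$$C\varepsilon^{-m}\sum_{\lambda=1,\frac12,\frac14,\dots}\sqrt\lambda\,\log(2/\lambda)\le C\varepsilon^{-m}.$$
This proves Theorem B. ∎

## 6. Genericity alone is not enough: proof of Theorem C

We construct an empty ball whose contact with the hypersurface is quartic in $k$ directions, in a way that persists under perturbation. We then place a neighborly polytope in the contact region.

**The hypersurface.** Write $m=k+l$, where
$$l\ge s:=\binom{k+1}2+\binom{k+2}3 .$$
Use coordinates $w=(x,y)\in\mathbb R^k\times\mathbb R^l$. Let $p_1,\dots,p_s$ be the monomials of degrees $2$ and $3$ in $x$, and put $p_j=0$ for $j>s$. Define
$$f(x,y)=\sum_{j=1}^l\bigl(y_j+p_j(x)\bigr)^2+|x|^4 .$$
Give $x$ weight $1$ and $y$ weight $2$. The lowest-weight part of $f$ has weight $4$ and is positive away from the origin. It is therefore comparable to $|y|^2+|x|^4$.

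Let $M_0$ be a smooth radial graph over the unit sphere with two properties. Near the north pole it is parametrized by
$$w\mapsto\bigl(w,\sqrt{1+f(w)-|w|^2}\bigr).$$
Apart from the pole, it lies outside the closed unit ball.

Let $M$ be $C^4$-close to $M_0$. Near the pole it is a graph $w\mapsto\Phi(w)$ over a fixed ball, and $\tilde f=|\Phi|^2-1$ is $C^4$-close to $f$.

**The contact persists.** For $w$ near $0$, put $J(w)=-\tilde f_{yy}^{-1}\tilde f_{yx}$. Let $\Theta(w)\in\mathbb R^s$ list the quadratic and cubic Taylor coefficients at $\xi=0$ of
$$\xi\mapsto\tilde f\bigl(w+(\xi,J(w)\xi)\bigr).$$
For $\tilde f=f$ we have $J(0,y)=0$ and $\Theta(0,y)=2(y_1,\dots,y_s)$. By Brouwer's theorem, $\Theta$ has a zero $w_0$ for every $M$ close to $M_0$, and we may take $w_0\to0$ as $M\to M_0$.

Introduce affine coordinates by $w=w_0+(\xi,J(w_0)\xi+\zeta)$, and put
$$F(\xi,\zeta)=\tilde f(w)-\tilde f(w_0)-d\tilde f_{w_0}(w-w_0).$$
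Its Taylor polynomial has no constant or linear terms. It has no $\xi\zeta$ terms, by the choice of $J$. It has no $\xi^2$ or $\xi^3$ terms, because $\Theta(w_0)=0$. Thus it has no terms of weight less than $4$. Since $F$ is $C^4$-close to $f$, Taylor's formula gives
$$c\,(|\zeta|^2+|\xi|^4)\le F\le C\,(|\zeta|^2+|\xi|^4)\tag{12}$$
on a neighborhood of $0$ that is independent of $M$.

The coordinates $w,\xi,\zeta$ are affine functions on $\mathbb R^D$. So $F$ is the restriction of a function of the form $P\mapsto|P|^2-1$ plus a small affine function. We denote this extension by $F$ too. Its sublevel sets are balls. For $M$ close enough to $M_0$, we have $F\ge c>0$ on the part of $M$ outside the neighborhood in (12).

**The sample.** Let $\xi_1,\dots,\xi_N$ be the points of $\varepsilon\mathbb Z^k$ with $|\xi_i|\le c\sqrt\varepsilon$, where $c$ is small enough that $F(\xi_i,0)<\varepsilon^2$. Then $N\asymp\varepsilon^{-k/2}$.

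By (12) and the intermediate value theorem, there is a positive multiple $\zeta_i$ of $(1,i,\dots,i^{l-1})$ with $F(\xi_i,\zeta_i)=\varepsilon^2$. The corresponding points $P_i\in M$ are $\varepsilon$-separated and lie on the sphere $\{F=\varepsilon^2\}$.

Add a maximal set of points of $M\cap\{F>\varepsilon^2\}$ while preserving $\varepsilon$-separation, and call the result $X$. By (12), every point of $M$ is within $C\varepsilon$ of $M\cap\{F>\varepsilon^2\}$. Hence $X$ is $O(\varepsilon)$-dense, and $|X|\asymp\varepsilon^{-m}$.

The polytope $\operatorname{conv}\{P_i\}$ belongs to $\operatorname{Del}X$. Let $j=\lfloor(l-1)/2\rfloor$, and let $I$ be any set of $j$ indices. The coefficients of the polynomial $\prod_{i\in I}(z-i)^2$ define a linear function of $\zeta$. It vanishes at $P_i$ for $i\in I$ and is positive at the other $P_i$. So each $I$ spans a Delaunay face, and
$$|\operatorname{Del}X|\ge\binom Nj\ge c\,|X|^{kj/(2m)} .$$

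These faces are simplices, by Vandermonde's determinant. Each lies on a sphere with all other points of $X$ strictly outside. They therefore survive small perturbations of $X$, so the bound is not an artifact of cospherical points.

For $k=5$ we have $s=50$. The construction applies when $m\ge55$, and gives
$$\frac{kj}{2m}\ge\frac{5(m-7)}{4m}\ge\frac{12}{11}.$$
For large $m$ we may take $k=\lfloor m^{1/3}\rfloor$, which gives the exponent $(\frac14+o(1))\,m^{1/3}$. ∎

## 7. Remarks

**Full-dimensional distributions.** Suppose the intensity has Lebesgue density at most $Cn$ and is supported in the unit ball. Apply Lemmas 3 and 4 with $\Lambda=\Lambda_0$ and $\pi=G$ the vertical projection, and then Lemma 6. This gives $\mathbb E|\operatorname{Del}X|=O(n)$. Dwyer's linear bound for the uniform distribution on a ball [11] thus holds for every bounded density with bounded support.

**Higher codimension.** Near-linear bounds fail in codimension at least two, as samples of two skew segments in $\mathbb R^3$ show. We do not determine the exponent for random samples of generic submanifolds of higher codimension.
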